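\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\swapnumbers

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathbf e}
\newcommand{\M}{\mathcal M}
\newcommand{\Tloc}{\mathbf T_{\mathrm{loc}}}

\title[Non-homogeneous local $Tb$]{Non-Homogeneous Local $Tb$ Theorem:\\ The Sharp Range of Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a local $Tb$ theorem for upper doubling measures of dimension $d$, with test functions in $L^p$ and $L^q$ and testing conditions in $L^{q'}$ and $L^{p'}$ on the cube itself, in the range $(d-1)(1/p+1/q)\le d$. For Lebesgue measure we show that the theorem fails outside this range. Thus Hofmann's local $Tb$ problem in $\R^n$ has a positive answer for all exponents if $n\le2$, and for $n\ge3$ precisely when $1/p+1/q\le n/(n-1)$.
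\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
A local $Tb$ theorem bounds a Calder\'on--Zygmund operator $T$ in terms of the action of $T$ and $T^*$ on two non-degenerate functions $b^1_Q$, $b^2_Q$ attached to each cube $Q$. The first such theorem is due to Christ \cite{Ch}, and Nazarov, Treil and Volberg \cite{NTV} extended it to non-doubling measures. Both use bounded test functions. For perfect dyadic operators it is enough to have, with the natural normalizations,
\[
b^1_Q\in L^p,\qquad b^2_Q\in L^q,\qquad Tb^1_Q\in L^{q'}(Q),\qquad T^*b^2_Q\in L^{p'}(Q)
\]
for any $1<p,q<\infty$, see \cite{AHMTT}. Hofmann \cite[Section 3.3.1]{Ho} asked whether this remains true for standard kernels. For Lebesgue measure it does if $1/p+1/q\le1$, by \cite{AY,AR}. Hyt\"onen and Nazarov \cite{HN} reached all exponents under the stronger `buffered' hypothesis, in which the last two conditions are imposed on $2Q$.

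In the non-homogeneous setting, Lacey and V\"ah\"akangas \cite{LV} treat upper doubling measures with $b_Q^j=\one_Q$, and they pose the problem of a local $Tb$ theorem with dual exponents. For measures of polynomial growth of degree $d$, the case $p=q=2$ is due to Lacey and Martikainen \cite{LM}. For the same measures, antisymmetric kernels and $p,q\le2$, Martikainen, Mourgoglou and Tolsa \cite{MMT} removed the buffer when
\[
\frac1p+\frac1q<1+\frac1{d\max\{p,q\}}\,.
\]
Recently Merlo, Mourgoglou and Puliatti \cite{MMP} obtained this range without antisymmetry, and in metric spaces. To our knowledge it is the largest known range, and their paper leaves upper doubling measures open.

We prove the unbuffered theorem, for upper doubling measures and general kernels, whenever
\begin{equation}\label{e.range}
(d-1)\Big(\frac1p+\frac1q\Big)\le d\,.
\end{equation}
This is no restriction if $d\le2$. We also show that Hofmann's problem has a negative answer for all remaining exponents. For instance, in $\R^3$ with $p=q$ the theorem was known for $p>5/3$. It is true if and only if $p\ge4/3$.

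\subsection{A local $Tb$ theorem}
We use the supremum norm on $\R^n$ and write $Q(x,r)=\{y:|x-y|\le r\}$. Let $\mu$ be a Radon measure which is upper doubling in the sense of \cite{Hy}: for some function $\lambda>0$, non-decreasing in $r$,
\[
\mu(Q(x,r))\le\lambda(x,r)\le C_\lambda\lambda(x,r/2)\,.
\]
Put $d=\log_2C_\lambda$. A complex kernel $K$ is \emph{standard} if, for some $\eta\in(0,1]$,
\begin{align*}
|K(x,y)|&\le\frac{C_K}{\lambda(x,|x-y|)}\,,\\
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|&\le\frac{|x-x'|^\eta}{|x-y|^\eta}\,\frac{C_K}{\lambda(x,|x-y|)}\,,
\end{align*}
the latter for $|x-y|\ge2|x-x'|$. A \emph{Calder\'on--Zygmund operator} is a bounded operator $T$ on $L^2(\mu)$ such that $Tf(x)=\int K(x,y)f(y)\,d\mu(y)$ off the support of any compactly supported $f$, with $K$ standard. We denote by $T^*$ its transpose for the pairing $\langle f,g\rangle=\int fg\,d\mu$.

\begin{itemize}
\item \emph{Local Testing Hypothesis.} There are constants $B$ and $\Tloc$ such that every cube $Q$ supports functions $b^1_Q,b^2_Q\in L^2(\mu)$ with
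\begin{gather}
\int b^1_Q\,d\mu=\int b^2_Q\,d\mu=\mu(Q),\quad
\int|b^1_Q|^p\,d\mu\le B^p\mu(Q),\quad \int|b^2_Q|^q\,d\mu\le B^q\mu(Q),\label{e.size}\\
\int_Q|Tb^1_Q|^{q'}\,d\mu\le\Tloc^{q'}\,\mu(Q),\qquad
\int_Q|T^*b^2_Q|^{p'}\,d\mu\le\Tloc^{p'}\,\mu(Q).\label{e.test}
\end{gather}
\end{itemize}
The $L^2$ assumptions on $T$ and on $b^j_Q$ are qualitative. They give a meaning to \eqref{e.test}.

\begin{theorem}\label{t.main}
Let $T$ be a Calder\'on--Zygmund operator satisfying the Local Testing Hypothesis with exponents $1<p,q<\infty$. Assume one of the following:
\begin{itemize}
\item[(1)] inequality \eqref{e.range} holds;
\item[(2)] the bounds \eqref{e.test} hold with the integrals taken over $2Q$.
\end{itemize}
Then $\|T\|_{L^s(\mu)\to L^s(\mu)}\lesssim1+\Tloc$ for every $1<s<\infty$. The implied constant depends only on $n,p,q,s,\eta,C_\lambda,C_K,B$.
\end{theorem}

\begin{theorem}\label{t.counter}
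Let $\mu$ be Lebesgue measure on $\R^n$, let $\lambda(x,r)=(2r)^n$, and let $1<p,q<\infty$ satisfy $(n-1)(1/p+1/q)>n$. There are a constant $C=C(n,p,q)$ and integral operators $T$ of arbitrarily large norm on $L^2$ with the following properties.
\begin{itemize}
\item[(1)] The kernel of $T$ is real, Lipschitz, supported in $[-1,2]^n\times[-1,2]^n$, and standard with $\eta=1$ and $C_K\le C$.
\item[(2)] Every cube $Q$ supports bounded functions $b^1_Q,b^2_Q$ which satisfy \eqref{e.size} with $B\le C$, and
$\|Tb^1_Q\|_{L^\infty(Q)}+\|T^*b^2_Q\|_{L^\infty(Q)}\le C$.
\end{itemize}
\end{theorem}

\begin{remark}
The choice $b^j_Q=\one_Q$, with $p$ and $q$ large, gives the main theorem of \cite{LV}. The choice $q=p'$ solves the problem posed there. Case (2) extends the buffered theorem of \cite{HN} to upper doubling measures.
\end{remark}

\begin{remark}
Theorem \ref{t.counter} also yields a single unbounded operator. Take operators $T_k$ with norms tending to infinity, translate the $k$th one by $(100k,0,\dots,0)$, and add them. A cube of side at most $10$ meets at most one of the translates of $[-1,2]^n$. On a larger cube, use the normalized indicator of the part outside all of them.
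\end{remark}

\begin{remark}
In \cite{MMT,MMP} the conditions \eqref{e.test} are imposed uniformly on all truncations of $T$. Our positive result covers that formulation too (Remark \ref{r.variants}). The counterexample concerns Hofmann's formulation, in which $T$ itself is tested. We do not decide whether \eqref{e.range} is needed when all truncations are tested, or when the kernel is antisymmetric.
\end{remark}

\subsection{Structure of the paper}
The proof of Theorem \ref{t.main} has two steps, following the plan of \cite{HN}. In Section \ref{s.cotlar} we control the maximal truncations of the test functions by a Cotlar inequality. The obstacle is the interaction of two test functions across the boundary of a cube. In \cite{MMT} this boundary is adapted to one of the functions. We cut along a smaller cube, selected after both functions are known. A similar selection of spheres underlies the div-curl lemma of Briane and Casado-D\'{\i}az \cite{BC}, where the exponent $1+1/(n-1)$ also occurs.

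Section \ref{s.corona} contains a local $Tb$ theorem for maximal truncations. Such theorems are known for doubling measures \cite{HN} and for measures of polynomial growth \cite{MMP}. We need one for upper doubling measures, and we derive it from the $T1$ theorem by a short argument. Its Lipschitz stopping functions are a form of the suppression of \cite{NTVv}.

Theorem \ref{t.counter} is proved in Sections \ref{s.model} and \ref{s.network}. We first build a martingale operator of large norm whose test functions have images bounded in $L^p$ and $L^q$, instead of $L^{q'}$ and $L^{p'}$. We then add an operator at one very small scale which cancels these images. It carries averages along thin wires, in the manner of the fast multipole method \cite{GR}. The cost of the wires is finite when \eqref{e.range} fails.

\section{Preliminaries}

\subsection{Notation}
Through Section \ref{s.corona}, implied constants may depend on the parameters listed in Theorem \ref{t.main}. We write $\|\cdot\|_s$ for the norm of a function in $L^s(\mu)$, or of an operator on that space, and $r_Q$ for half the side length of $Q$. The centered maximal function
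\[
\M_sf(x)=\sup_{r>0}\Big(\frac1{\mu(Q(x,r))}\int_{Q(x,r)}|f|^s\,d\mu\Big)^{1/s}
\]
is of weak type $(s,s)$, by the Besicovitch covering theorem. The function $\inf_z\lambda(z,r+|x-z|)$ is at most $\lambda(x,r)$ and dominates $\mu$ with the same $C_\lambda$. Using it in place of $\lambda$, we may assume that $\lambda(x,r)\le C_\lambda\lambda(y,r)$ for $|x-y|\le r$; compare \cite{HLYY}.

\subsection{Truncations}
Let $\chi(t)=\min\{1,(t-1)_+\}$, with the convention $\chi(t/0)=1$. For $r\le s$ put
\begin{align*}
T_{r,s}f(x)&=\int K(x,y)\Big[\chi\Big(\frac{|x-y|}r\Big)-\chi\Big(\frac{|x-y|}s\Big)\Big]f(y)\,d\mu(y),\\
T_\sharp f(x)&=\sup_{\epsilon>0}\Big|\int_{|x-y|>\epsilon}K(x,y)f(y)\,d\mu(y)\Big|\,.
\end{align*}
Since $\chi$ is an average of indicators of half-lines, $|T_{r,s}f|\le2T_\sharp f$. Summing over dyadic annuli gives
\begin{gather}
\int_{r\le|x-y|\le s}\frac{d\mu(y)}{\lambda(x,|x-y|)}\lesssim1+\log\frac sr\,,\qquad |T_{r,s}1|\lesssim\log\frac sr\,,\label{e.log}\\
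|T_{r,s}1(x)-T_{r,s}1(x')|\lesssim\Big(\frac{|x-x'|}r\Big)^\eta,\qquad|x-x'|\le10r\,.\label{e.holder}
\end{gather}
We call $K$ \emph{truncated} if, for some $\delta>0$, it vanishes unless $\delta\le|x-y|\le2/\delta$. In that case $T$ denotes the integral operator, which is bounded on every $L^s(\mu)$ by \eqref{e.log}, and we allow $r=0$ and $s=\infty$ above. We abbreviate
\[
V(x;r,s)=|T_{r,s}1(x)|+|T^*_{r,s}1(x)|\,.
\]

\subsection{Regular cubes}
A cube $Q$ is \emph{regular} if $\mu(Q)>0$ and
\[
\mu(2Q)\le\beta\mu(Q),\qquad\mu\big((1+\tau)Q\setminus(1-\tau)Q\big)\le\beta\tau\mu(Q)\quad(0<\tau<1).
\]
Here $\beta=\beta(n,C_\lambda)$ is fixed by the following standard lemma.

\begin{lemma}\label{l.regular}
For $\mu$-almost every $x$ and every $r>0$ there is a regular cube $Q(x,\rho)$ with $\rho\le r$ and
\begin{equation}\label{e.chain}
\sum_{j\ge0\,:\,2^j\rho\le8r}\frac{\mu(Q(x,2^j\rho))}{\lambda(x,2^j\rho)}\lesssim1\,.
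\end{equation}
\end{lemma}

\begin{proof}
Let $r_i=4^{-i}r$ and $\beta_0=2\cdot4^{\max\{n,d\}}$. For $\mu$-almost every $x$ we have $\liminf_{t\to0}t^{-n}\mu(Q(x,t))>0$. So there is a first $i\ge1$ with $\mu(Q(x,r_{i-1}))\le\beta_0\mu(Q(x,r_i))$. For $l<i$,
\[
\mu(Q(x,r_l))\le\beta_0^{-l}\lambda(x,r)\le2^{-l}\lambda(x,r_l).
\]
This gives \eqref{e.chain} for every $\rho\in[r_i,2r_i]$. Let $\nu$ be the image of $\mu|_{Q(x,r_{i-1})}$ under $y\mapsto|y-x|$. The weak type $(1,1)$ inequality on the line provides such a $\rho$ with $\nu([\rho-t,\rho+t])\lesssim t\|\nu\|/r_i$ for all $t>0$. Then $Q(x,\rho)$ is regular.
\end{proof}

\subsection{Two known theorems}
The first is the bound for maximal truncations in \cite{LMY}; see also \cite{BD,HLYY}. Every Calder\'on--Zygmund operator satisfies
\begin{equation}\label{e.sharp}
\|T_\sharp f\|_s\lesssim_s(1+\|T\|_2)\|f\|_s\,,\qquad1<s<\infty\,.
\end{equation}
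The second is the main theorem of \cite{HM}, with both accretive functions equal to $1$. Let $\nu$ be an upper doubling measure on a geometrically doubling metric space, and let $S$ be an $L^2(\nu)$-bounded Calder\'on--Zygmund operator. Suppose that for every ball $D$ there are constants $c,c'$ with
\begin{equation}\label{e.HM}
\int_D|S1-c|^2+|S^*1-c'|^2\,d\nu\le A^2\nu(5D),\qquad|\langle S\one_D,\one_D\rangle|\le A\nu(5D).
\end{equation}
Then $\|S\|_2\lesssim1+A$. We need a version without sharp indicators.

\begin{lemma}\label{l.T1}
If $K$ is truncated, then $\|T\|_2\lesssim1+\mathfrak t$, where
\[
\mathfrak t^2=\sup_Q\frac1{\mu(3Q)}\int_QV(x;0,r_Q)^2\,d\mu(x)\,.
\]
\end{lemma}

\begin{proof}
We add a variable, so that all balls have small boundaries. Equip $\R^n\times\R$ with the metric $|x-y|+|s-t|$, the measure $\nu=\mu\times ds$, and the dominating function $2r\lambda(x,r)$. Let $S$ have the kernel
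\[
\frac{K(x,y)}{|x-y|}\Big(1-\frac{|s-t|}{|x-y|}\Big)_+\,.
\]
It is standard and truncated, and its integral in $s$ or in $t$ is $K(x,y)$. So $S1=T1$ and $S^*1=T^*1$. Testing on functions $f(x)\one_{[0,L]}(s)$ and letting $L\to\infty$ gives $\|T\|_2\le\|S\|_2$.

Let $D$ be the ball of center $(x_0,s_0)$ and radius $r$, and let $Q=Q(x_0,r)$. Then $\nu(5D)\ge2r\mu(3Q)$. By \eqref{e.holder}, $T1-T_{0,r}1$ has oscillation $O(1)$ on $Q$, and likewise for $T^*$. This gives the first inequality in \eqref{e.HM} with $A\lesssim1+\mathfrak t$. For $(x,s)\in D$, the difference $S\one_D(x,s)-T_{0,2r}1(x)$ is an integral over points outside $D$ at distance at most $8r$ from $(x,s)$. By \eqref{e.log} for $\nu$, its modulus is at most a constant times
\[
1+\log\frac r{r-|x-x_0|-|s-s_0|}\,.
\]
Integrating first in $s$, we see that the integral of this function over $D$ is $O(r\mu(Q))$. Since $T_{0,2r}1=T_{0,r}1+O(1)$, the second inequality in \eqref{e.HM} follows.
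\end{proof}

\section{Control of the Maximal Truncations}\label{s.cotlar}

Dividing $T$ by $1+\Tloc$, we assume that $\Tloc\le1$.

\begin{proposition}\label{p.cotlar}
Under the assumptions of Theorem \ref{t.main}, for every $\epsilon\in(0,1)$ there is $A(\epsilon)$, depending only on $\epsilon$ and the parameters, such that every regular cube $Q$ satisfies
\begin{equation}\label{e.tight}
\mu\big(\{x\in Q:T_\sharp b^1_Q(x)+(T^*)_\sharp b^2_Q(x)>A(\epsilon)\}\big)\le\epsilon\mu(Q)\,.
\end{equation}
\end{proposition}

\subsection{A Cotlar inequality}
Let $f=b^1_Q$ and $0<\tau<1$. We claim that, for $\mu$-almost every $x\in(1-\tau)Q$,
\begin{equation}\label{e.cotlar}
T_\sharp f(x)\lesssim_\tau m(x):=\M_pf(x)+\M_{q'}(\one_QTf)(x)\,.
\end{equation}
The same argument applies to $T^*$ and $b^2_Q$. The proposition then follows from the weak type bounds for $\M_p$ and $\M_{q'}$, since $\mu(Q\setminus(1-\tau)Q)\le\beta\tau\mu(Q)$.

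\begin{proof}[Proof of inequality \eqref{e.cotlar}]
Consider the truncation at a radius $r$. If $r>\tau r_Q$, the size estimate bounds it by $C_\tau\M_1f(x)$. Otherwise let $R=Q(x,\rho)\subset Q$ be given by Lemma \ref{l.regular}. By \eqref{e.chain}, the truncation differs by $O(\M_1f(x))$ from
\[
a=\int_{|x-y|>2\rho}K(x,y)f(y)\,d\mu(y)\,.
\]
By the smoothness of $K$,
\begin{equation}\label{e.far}
|T(f\one_{(2R)^c})(z)-a|\lesssim\M_1f(x),\qquad z\in R\,.
\end{equation}
Let $g=b^2_R$. In case (2) of the theorem, pairing \eqref{e.far} with $g$ gives
\[
a\mu(R)=\langle Tf,g\rangle-\langle f\one_{2R},T^*g\rangle+O(m(x)\mu(R)).
\]
Both pairings are $O(m(x)\mu(R))$, by H\"older's inequality.

In case (1), use the regularity of $R$ and H\"older's inequality to fix $\tau_0\gtrsim1$, $\tau_0\le1/2$, with $\int_{R\setminus(1-\tau_0)R}|g|\,d\mu\le\mu(R)/2$. Let $U$ be the cube given by Lemma \ref{l.flux} below. Then $|\int_Ug\,d\mu|\ge\mu(R)/2$. Pairing \eqref{e.far} with $g\one_U$ gives
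\[
|a|\mu(R)\lesssim|\langle T(f\one_{(2R)^c}),g\one_U\rangle|+m(x)\mu(R).
\]
Since $f,g\in L^2(\mu)$, we have the identity
\begin{equation}\label{e.identity}
\begin{split}
\langle T(f\one_{(2R)^c}),g\one_U\rangle={}&\langle Tf,g\one_U\rangle-\langle f\one_U,T^*g\rangle\\
&+\langle T(f\one_U),g\one_{R\setminus U}\rangle-\langle T(f\one_{2R\setminus U}),g\one_U\rangle\,.
\end{split}
\end{equation}
The first two terms involve $Tf$ only on $Q$ and $T^*g$ only on $R$. They are $O(m(x)\mu(R))$ by H\"older's inequality. The last two terms are bounded by the corresponding absolute kernel integrals, as one sees by exhausting the complement of the closed cube $U$ by compact sets. Lemma \ref{l.flux} bounds these integrals by $C\M_pf(x)\mu(R)$.
\end{proof}

\subsection{Selection of the cut}
This is the only place where \eqref{e.range} is used.

\begin{lemma}\label{l.flux}
Assume \eqref{e.range}. Let $R$ be regular, $0<\tau_0\le1/2$, $f\in L^p(\mu)$ and $g\in L^q(\mu)$. There is $t\in[1-\tau_0,1]$ such that $U=tR$ satisfies
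\[
\int_U\int_{2R\setminus U}\frac{|f(x)g(y)|+|g(x)f(y)|}{\lambda(x,|x-y|)}\,d\mu(y)\,d\mu(x)
\lesssim_{\tau_0}\mu(R)^{1-\frac1p-\frac1q}\|f\one_{2R}\|_p\|g\one_{2R}\|_q\,.
\]
\end{lemma}

\begin{proof}
Put $\theta=1/p+1/q$. If $\theta\le1$, we lower $p$ and $q$ until $\theta$ is slightly larger than $1$. By H\"older's inequality this only strengthens the claim. So let $1<\theta<2$. Then \eqref{e.range} says $d\le\theta/(\theta-1)$, and by increasing $d$ we may assume
\[
d>2,\qquad\theta=1+\frac1{d-1}\,.
\]
Normalize so that $R=Q(0,1)$, $\mu(R)=1$, and both norms on the right equal $1$. Then $\lambda(x,2^{-j})\gtrsim2^{-jd}$ for $x\in R$ and $j\ge0$.

For $k\ge0$ let $E_k=\{x\in2R:2^k\le1+|f|^p+|g|^q<2^{k+1}\}$. Let $\nu_k$ be the image of $2^k\mu|_{E_k}$ under $x\mapsto|x|$, so that $\sum_k\|\nu_k\|\lesssim1$. Put
\[
a_k(t)=\sup_{h>0}h^{-1}\nu_k([t-h,t+h]).
\]
For $Y>0$ we have $|\{a_k>Y\}|\lesssim\|\nu_k\|/Y$, and hence $\int\min\{a_k,Y\}^\theta\,dt\lesssim Y^{\theta-1}\|\nu_k\|$. Take $Y=C/\tau_0$ with $C$ large. Then $\sup_ka_k\le Y$ on at least half of $[1-\tau_0,1]$, and in that half there is a point $t$ with
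\begin{equation}\label{e.goodt}
\sum_ka_k(t)^\theta\lesssim_{\tau_0}1\,.
\end{equation}
Fix this $t$, and write $a_k=a_k(t)$ and $A_k=2^{-k}a_k$.

Let $I_{kl}$ be the integral of $1/\lambda(x,|x-y|)$ over $(U\cap E_k)\times(E_l\setminus U)$. If $x\in U$, $y\notin U$ and $2^{1-j}<|x-y|\le2^{2-j}$, then both points lie in the layer $\{z:||z|-t|\le2^{2-j}\}$. This layer meets $E_k$ in a set of measure $O(2^{-j}A_k)$. Using either \eqref{e.log} or the lower bound for $\lambda$, we obtain
\[
I_{kl}\lesssim\sum_{j\ge0}\min\{2^{-j}A_k,\,2^{-j}A_l,\,2^{j(d-2)}A_kA_l\}
\lesssim\min\{A_k,A_l\}\max\{A_k,A_l\}^{\theta-1}.
\]
In the last step we split the sum at $2^{-j}=\max\{A_k,A_l\}^{1/(d-1)}$. It follows that $I_{kl}\lesssim A_k^\kappa A_l^{\theta-\kappa}$ for every $\kappa\in[\theta-1,1]$. We may take $\kappa=1/p\pm\epsilon$, where $\epsilon=\min\{1/p',1/q'\}$. With the sign of $k-l$ this gives
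\[
2^{k/p+l/q}I_{kl}\lesssim2^{-\epsilon|k-l|}a_k^\kappa a_l^{\theta-\kappa}\le2^{-\epsilon|k-l|}(a_k^\theta+a_l^\theta).
\]
Summing over $k,l$ and using \eqref{e.goodt} bounds the term with $f(x)g(y)$. The other term is treated in the same way, with $p$ and $q$ exchanged.
\end{proof}

\begin{remark}\label{r.variants}
The proof of \eqref{e.cotlar} has two useful variants.

First, let $T$ be replaced by its sharp truncation at a radius $\delta>0$, and consider only $r>\delta$. Then \eqref{e.identity} follows from Fubini's theorem, without any $L^2$ assumption. The jump of the kernel contributes $O(\M_1f(x))$ to \eqref{e.far}. So \eqref{e.tight} also holds if \eqref{e.test} is assumed uniformly for all truncations, as in \cite{MMT,MMP}. Proposition \ref{p.corona} and inequality \eqref{e.sharp} then bound the truncations uniformly.

Second, for Lebesgue measure one can take $R$ to be a dyadic cube containing $x$, of side comparable to $r$. Together with \cite[Theorem 2.13]{HN}, this proves case (1) when test functions are given only on dyadic cubes.
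\end{remark}

\section{The Corona Argument}\label{s.corona}

\begin{proposition}\label{p.corona}
Let $K$ be a truncated standard kernel, and let $1<p\le2$. Suppose that every regular cube $Q$ supports functions $b^1_Q,b^2_Q$ with integral $\mu(Q)$, with $\|b^j_Q\|_p\le B\mu(Q)^{1/p}$, and satisfying \eqref{e.tight} for all $\epsilon\in(0,1)$. Then $\|T\|_2$ is bounded by a constant depending only on the parameters and on the function $A(\cdot)$.
\end{proposition}

We first explain how this completes the proof of the positive result.

\begin{proof}[Proof of Theorem \ref{t.main}]
The operators $T_{\delta,1/\delta}$ have truncated, uniformly standard kernels, and their maximal truncations are at most $2T_\sharp$. We apply Proposition \ref{p.cotlar}, then Proposition \ref{p.corona} with the exponent $\min\{p,q,2\}$, and then \eqref{e.sharp}. This shows that they are uniformly bounded on each $L^s(\mu)$. Let $T_0$ be a weak limit as $\delta\to0$. It obeys the same bounds.

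We have $\langle(T-T_0)f,g\rangle=0$ when $f$ and $g$ have disjoint compact supports. By inner regularity, this holds whenever $fg=0$. So $T-T_0$ is multiplication by some $w\in L^\infty(\mu)$. For a regular cube $Q$ centered at $x$,
\[
|w(x)|\mu(Q)\le\int_Q|Tb^1_Q|+|T_0b^1_Q|+|w-w(x)||b^1_Q|\,d\mu\,.
\]
The first two terms are $O(\mu(Q))$. For almost every $x$, the third is $o(\mu(Q))$ as $Q$ shrinks. Thus $\|w\|_\infty\lesssim1$.
\end{proof}

The rest of this section proves Proposition \ref{p.corona}. We cut the scales into coronas, on each of which $T1$ or $T^*1$ changes by a fixed large amount $\Lambda$. The test functions will show that there cannot be many coronas.

\subsection{The stopping functions}
Let $N=\|T\|_2$, which we may assume is large. By Lemma \ref{l.T1} there is a cube $Q_0$, with $r_0=r_{Q_0}$, such that $\int_{Q_0}V(x;0,r_0)^2\,d\mu\gtrsim N^2\mu(3Q_0)>0$. Normalize so that $\mu(3Q_0)=1$. By \eqref{e.sharp} applied to $\one_{3Q_0}$, we also have $\int_{Q_0}V(x;0,r_0)^4\,d\mu\lesssim N^4$. Hence there is $E\subset Q_0$ with
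\[
\mu(E)\ge\kappa\gtrsim1,\qquad V(x;0,r_0)\gtrsim N\quad(x\in E).
\]

Let $\Phi_0(x)=\frac1{10}\operatorname{dist}(x,\R^n\setminus2Q_0)$. Given $\Phi_j$, let $\rho_j(x)$ be the largest $r\in[0,\Phi_j(x)]$ with $V(x;r,\Phi_j(x))\ge\Lambda$, and let $\rho_j(x)=0$ if there is none. Put
\[
\Phi_{j+1}(x)=\inf_y\Big\{\rho_j(y)+\tfrac1{10}|x-y|\Big\}.
\]
These functions are $\frac1{10}$-Lipschitz, and $0\le\Phi_{j+1}\le\rho_j\le\Phi_j$. If $\Lambda$ is large, then
\begin{equation}\label{e.upper}
V(x;r,\Phi_j(x))\le2\Lambda,\qquad\Phi_{j+1}(x)\le r\le\Phi_j(x)\,.
\end{equation}
Indeed, by \eqref{e.log} and continuity in $r$, we may assume $\Phi_{j+1}(x)<r\le\Phi_j(x)/2$. There is then $y$ with $\rho_j(y)<r$ and $|x-y|<10r$. Thus $|\Phi_j(y)-\Phi_j(x)|<r$, so $r<\Phi_j(y)$ and $\Phi_j(y)\simeq\Phi_j(x)$. By \eqref{e.log} and \eqref{e.holder},
\[
V(x;r,\Phi_j(x))\le V(y;r,\Phi_j(y))+C\le\Lambda+C.
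\]

Define
\[
D_j(x)=\max\big\{|T_{r,\Phi_j(x)}1(x)|:\Phi_{j+1}(x)\le r\le\Phi_j(x)\big\},
\]
and define $D_j^*$ in the same way for $T^*$. Then $D_j+D_j^*\ge\Lambda$ wherever $\Phi_{j+1}>0$. If $x\in E$ and $\Phi_k(x)=0$, then \eqref{e.upper} gives $N\lesssim k\Lambda$. We shall choose $k$ and $\Lambda$ depending only on the admissible data. So we may suppose, for a contradiction, that $\Phi_k>0$ on $E$. After exchanging $T$ and $T^*$ if necessary, we then have
\begin{equation}\label{e.many}
\frac1k\sum_{j=0}^{k-1}\int\frac{D_j}\Lambda\,d\mu\ge\frac\kappa2\,.
\end{equation}

\subsection{Quasi-orthogonality}
Choose a measurable $r_j(x)$ at which the maximum defining $D_j(x)$ is attained, and put $L_jf(x)=T_{r_j(x),\Phi_j(x)}f(x)$. The kernel of $L_j$ vanishes unless
\begin{equation}\label{e.support}
\Phi_{j+1}(x)\le|x-y|\le2\Phi_j(x).
\end{equation}
In particular it is supported in $2Q_0\times2Q_0$. Choose $g_j$ with $|g_j|\le\one_{2Q_0}$ and $g_jL_j1=D_j$, and set
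\[
\phi_j=L_j^*g_j-D_j\,.
\]

\begin{lemma}\label{l.Lj}
We have $\|L_j\|_s\lesssim_s\Lambda$ for $1<s<\infty$. For some $\vartheta=\vartheta(p)>0$ and every finite set $I$ of indices,
\begin{equation}\label{e.orth}
\Big\|\frac1{\Lambda|I|}\sum_{j\in I}\phi_j\Big\|_{p'}\lesssim\big(|I|^{-1/2}+\Lambda^{-1}\big)^\vartheta\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi\ge0$ be $\frac1{10}$-Lipschitz. The function $\chi(|x-y|/\Phi(x))$ has local Lipschitz constant $O(|x-y|^{-1})$ in both variables. It equals $\chi(|x-y|/\Phi(y))$ unless $|x-y|\simeq\Phi(x)$. Hence $C_jf(x)=T_{\Phi_{j+1}(x),\Phi_j(x)}f(x)$ has a truncated standard kernel. Moreover, $(C_j)_{0,r}1(x)$ and $(C_j^*)_{0,r}1(x)$ differ by $O(1)$ from $T_{\Phi_{j+1}(x),r'}1(x)$ and $T^*_{\Phi_{j+1}(x),r'}1(x)$, where $r'$ is the point of $[\Phi_{j+1}(x),\Phi_j(x)]$ nearest to $r$. These are $O(\Lambda)$ by \eqref{e.upper}, so Lemma \ref{l.T1} gives $\|C_j\|_2\lesssim\Lambda$. Since $|L_jf|\lesssim(C_j)_\sharp f+\M_1f$, the first claim follows from \eqref{e.sharp}. In particular $\|\phi_j\|_s\lesssim_s\Lambda$.

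Next, for $|y-y'|\le2\Phi_{j+1}(y)$,
\begin{equation}\label{e.smooth}
|D_j(y)-D_j(y')|+|L_j^*g_j(y)-L_j^*g_j(y')|\lesssim\Big(\frac{|y-y'|}{\Phi_{j+1}(y)}\Big)^\eta\,.
\end{equation}
For $D_j$ this follows from \eqref{e.log} and \eqref{e.holder}, because $\Phi_j$ and $\Phi_{j+1}$ change by factors $1+O(|y-y'|/\Phi_{j+1}(y))$. For $L_j^*g_j$, note that the kernel $L_j(x,y)$ satisfies the smoothness estimate in $y$, and by \eqref{e.support} it vanishes unless $|x-y|\gtrsim\Phi_{j+1}(y)$.

For $i<j$, the identity $g_jL_j1=D_j$ gives
\[
\langle\phi_j,\overline{\phi_i}\rangle=\iint g_j(x)L_j(x,y)\big(\overline{\phi_i(y)}-\overline{\phi_i(x)}\big)\,d\mu(y)\,d\mu(x).
\]
Here $|x-y|\le2\Phi_j(x)\le2\Phi_{i+1}(x)$. By \eqref{e.smooth} the inner integral is $O(1)$, so $|\langle\phi_j,\overline{\phi_i}\rangle|\lesssim1$. The function in \eqref{e.orth} therefore has $L^2$ norm $O(|I|^{-1/2}+\Lambda^{-1})$. Its $L^{2p'}$ norm is $O(1)$, and \eqref{e.orth} follows by interpolation.
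\end{proof}

\subsection{Counting the coronas}
For a set $I$ of indices let $F_I=(\Lambda|I|)^{-1}\sum_{j\in I}D_j$. Then $0\le F_I\le2\cdot\one_{2Q_0}$.

\begin{lemma}\label{l.count}
Let $I$ be an interval of indices with equal halves $I_-<I_+$, and let $0<\epsilon<1/2$. Then
\[
\int F_I\,d\mu\lesssim\|F_{I_+}-F_{I_-}\|_{p'}+\epsilon^{1/p'}+\frac{A(\epsilon)+\log(1/\epsilon)}\Lambda+\big(|I|^{-1/2}+\Lambda^{-1}\big)^\vartheta.
\]
\end{lemma}

\begin{proof}
Write $F_\pm=F_{I_\pm}$ and $m=\min I_+$. It suffices to bound $\int F_+\,d\mu$, and $F_+$ vanishes where $\Phi_m=0$. Apply Lemma \ref{l.regular} with $r=\Phi_m(x)$, and then the Besicovitch theorem. We obtain regular cubes $R\subset2Q_0$ with bounded overlap which cover almost all of $\{\Phi_m>0\}$. Let $b_R=b^1_R$ and $b=\sum_Rb_R$. Then $\sum_R\mu(R)\lesssim1$ and $\|b\|_p\lesssim1$. We have
\[
\int F_+\,d\mu\le\sum_R\langle\one_R,F_+\rangle=\sum_R\langle\one_R-b_R,F_+-F_-\rangle+\sum_R\langle\one_R-b_R,F_-\rangle+\langle b,F_+\rangle.
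\]
The first sum is $O(\|F_+-F_-\|_{p'})$. By \eqref{e.smooth}, $F_-$ has oscillation $O(1/\Lambda)$ on each $R$. As $\one_R-b_R$ has mean zero, the second sum is $O(1/\Lambda)$. For the last term, write
\[
\langle b,D_j\rangle=\langle L_jb,g_j\rangle-\langle b,\phi_j\rangle .
\]
The terms with $\phi_j$ are controlled by \eqref{e.orth}. It remains to show that, for $j\ge m$,
\begin{equation}\label{e.L1}
\|L_jb_R\|_1\lesssim\big(\Lambda\epsilon^{1/p'}+A(\epsilon)+\log(1/\epsilon)\big)\mu(R)\,.
\end{equation}

Let $Z$ be the union of $(1+\epsilon)R\setminus R$ and $\{z\in R:T_\sharp b_R(z)>A(\epsilon)\}$. Then $\mu(Z)\lesssim\epsilon\mu(R)$. By H\"older's inequality and Lemma \ref{l.Lj}, the integral over $Z$ is $O(\Lambda\epsilon^{1/p'}\mu(R))$. On $R\setminus Z$ we have $|L_jb_R|\le2A(\epsilon)$.

Finally, write $R=Q(x,\rho)$ and fix $y\in R$. If $L_j(z,y)\ne0$, then $|z-y|\le2\Phi_m(z)$, and so $|z-x|\le4\Phi_m(x)$. The integral of $|L_j(z,y)|$ over $z\in2R\setminus(1+\epsilon)R$ is $O(\log(1/\epsilon))$ by \eqref{e.log}. Its integral over $z\notin2R$ is $O(1)$ by \eqref{e.chain}. Since $\|b_R\|_1\lesssim\mu(R)$, this proves \eqref{e.L1}.
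\end{proof}

\begin{proof}[Conclusion of the proof of Proposition \ref{p.corona}]
Take $k=4^h$. Let $e_l$ be the average of $\|F_I\|_2^2$ over the dyadic intervals $I\subset[0,k)$ of length $2^l$. Then $0\le e_l\le4$. By the parallelogram law, the average of $\|F_{I_+}-F_{I_-}\|_2^2$ over the same intervals is $4(e_{l-1}-e_l)$. This is at most $16/h$ for some $l\in(h,2h]$. As the functions $F_I$ are bounded, the average of $\|F_{I_+}-F_{I_-}\|_{p'}$ is then $O(h^{-1/p'})$. Averaging Lemma \ref{l.count} at this level and using \eqref{e.many}, we get
\[
\kappa\lesssim h^{-1/p'}+\epsilon^{1/p'}+\frac{A(\epsilon)+\log(1/\epsilon)}\Lambda+\big(2^{-h/2}+\Lambda^{-1}\big)^\vartheta.
\]
This is false if we choose first $\epsilon$ small, and then $\Lambda$ and $h$ large. Hence $N\lesssim k\Lambda$.
\end{proof}

\section{A Martingale Model}\label{s.model}

From now on $\mu$ is Lebesgue measure, and implied constants depend only on $n,p,q$. This section uses only the inequality $1/p+1/q>1$. We write $\e=(1,\dots,1)$, $z_Q$ for the lower corner of $Q$, and $\langle f\rangle_Q$ for the mean of $f$ on $Q$. Inequalities between points are meant coordinatewise.

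Let $L$ be a large multiple of $3$. The cubes of \emph{generation} $j$ are the half-open cubes of the standard grid of side $L^{-j}$. Fix real Lipschitz functions $u$ and $v$ such that
\[
\operatorname{supp}u\subset[\tfrac23,1]^n,\quad|u|\le1,\quad u\not\equiv0,\quad\int u=0;\qquad\operatorname{supp}v\subset[0,\tfrac13]^n,\quad\int v=1.
\]
Let $u'(x)=u(\e-x)$ and $v'(x)=v(\e-x)$. Denote the copies of these functions on a cube $I$ by $u_I$, and so on. Each cube will be given a type $0$, $1$ or $2$, and accordingly we set
\[
\widetilde A_If=0,\qquad\widetilde A_If=u_I\langle v_If\rangle_I,\qquad\text{or}\qquad\widetilde A_If=v'_I\langle u'_If\rangle_I\,.
\]
Define $A_I$ in the same way, with each of the four functions replaced by its averages over the children of $I$. We denote these step functions by $\bar u_I$, and so on.

\begin{proposition}\label{p.model}
Let $N$ be a large power of $2$. There are $H$ and $C_N$, independent of $L$, and an assignment of types with the following properties. Only cubes in $[0,1)^n$ of generations $0,\dots,H-1$ have non-zero type, and $A=\sum_IA_I$ satisfies $\|A1\|_2\gtrsim N$. Every cube $I$ of generation at most $H$ supports a function $f_I$, constant on cubes of generation $H$, such that
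\[
\langle f_I\rangle_I=1,\quad\|f_I\|_\infty\le C_N,\quad\|f_I\|_p\lesssim|I|^{1/p},\quad\Big\|\sum_{J\subset I}A_Jf_I\Big\|_p\lesssim|I|^{1/p}\log N\,.
\]
The same holds for the transposes, with $q$ in place of $p$.
\end{proposition}

Choose $\alpha,\gamma\in(0,1)$ with
\begin{equation}\label{e.alpha}
\alpha<\gamma^2/p,\qquad1-\alpha<\gamma^2/q\,,
\end{equation}
and put $s=\max\{p,q\}/(1-\gamma)$. A large constant $\Gamma$ and then a small constant $\delta$ will be chosen below.

\subsection{Assignment of types}
Choose $x$ uniformly in $[0,1)^n$, and follow the cubes containing it down through the generations. At a cube $I$ of type $1$ or $2$, a random walk takes the step $\bar u_I(x)$ or $\bar u'_I(x)$. Given the past, each step has the same distribution. It has mean zero, modulus at most $1$, and variance $\sigma^2\gtrsim1$. The type of the next cube is determined from the past as follows.

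Time is divided into \emph{rounds} of sizes $M=N,N/2,N/4,\dots$, and each round is divided into \emph{blocks}. All cubes of the $i$th block have type $1$ if $i$ is odd, and type $2$ if $i$ is even. The block has an integer \emph{amplitude} $a_i$, and its first $a_i^2$ steps form its \emph{window}. We write $W$ for the walk restarted from $0$ at the beginning of the current block. The rules for a round of size $M$ are these.
\begin{itemize}
\item[(1)] We have $a_1=M$, $a_2=\lceil\delta^\alpha M\rceil$ and $a_3=\lceil\delta M\rceil$. The first two blocks consist of their windows.
\item[(2)] A block with $i\ge3$ \emph{fails} as soon as $|W|\ge M$ or its length reaches $M^4$, even within its window. If it has not failed, it \emph{returns} at the first time, not before the end of its window, at which $|W|\le1$. Let $z_i$ be the maximum of $|W|$ over the block.
\item[(3)] After a return with $z_i\le\Gamma$, the whole process stops. After a return with $z_i>\Gamma$ and $i<3+\log_2M$, the next block begins, with $a_{i+1}=\lceil z_i/\Gamma\rceil$. In all other cases the round \emph{fails}.
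\item[(4)] After a failed round, a round of size $M/2$ begins if $\delta M/2\ge1$. Otherwise the process stops.
\end{itemize}
Once the process has stopped, all further cubes have type $0$. The number of steps is bounded by some $H=H(N)$. The function $A1$ is the sum of the orthogonal functions $\bar u_I$ over the cubes of type $1$. The first block alone gives $\|A1\|_2\ge\sigma N$.

\begin{lemma}\label{l.fail}
For a suitable $\Gamma$, each round fails with conditional probability $O(\delta^\gamma)$, where the constant is independent of $\delta$.
\end{lemma}

\begin{proof}
Condition on the past at the start of a block $i\ge3$. We claim that $\mathbf P(z_i\ge t)\lesssim a_i/t$. Within the window this is Doob's inequality. After the window, $W$ does not change sign until the block ends. So $|W|$ is then a martingale of mean at most $a_i$, and Doob's inequality applies again. Consequently $\mathbf Ez_i^\gamma\lesssim a_i^\gamma$.

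Put $a_{i+1}=0$ if there is no next block in the round. Then $a_{i+1}\le2z_i/\Gamma$. For large $\Gamma$ we get $a_i\le M$ and $\mathbf Ea_i^\gamma\le2^{3-i}a_3^\gamma$. The probability that some block with $i\ge3$ reaches $|W|\ge M$ is therefore at most $C\sum_{i\ge3}\mathbf E(a_i/M)^\gamma\lesssim\delta^\gamma$. The block numbered $3+\log_2M$ occurs with probability at most $a_3^\gamma/M\lesssim\delta^\gamma$. Finally, optional stopping of $W^2-\sigma^2t$ shows that a block has expected length $O(M^2)$. So some block reaches length $M^4$ with probability $O(M^{-2}\log M)$, which is $O(\delta)$ because $\delta M\ge1$.
\end{proof}

\subsection{The test functions}
If $I$ contains no cube of non-zero type, take $f_I=\one_I$. Otherwise, condition on $x\in I$. The function $f_I$ will be the final value of a martingale $f$ which starts from $1$. We write the running sum of the terms $A_Jf_I$ as a \emph{pending} part $X$ plus a \emph{remainder}. Both start from $0$.

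In a block of type $1$, the martingale does not move. Then $A_Jf_I=f\bar u_J$, so the block contributes $fW$, with $W$ its final value. If the block returns, we add this to the remainder. Otherwise we add it to $X$. If the martingale started inside the block, at $W=W_0$, the additional term $-W_0$ is added to $X$.

Suppose that a block of type $2$ and amplitude $a$ is entered with pending part $X$. At each cube $J$ of its window, give the martingale the increment $-X\bar u'_J/(\sigma^2a^2)$. Then
\[
A_Jf_I=-\frac X{a^2}\,\bar v'_J=-\frac X{a^2}-\frac X{a^2}(\bar v'_J-1).
\]
We add the first term to the pending part and the second to the remainder. The pending part thus decreases linearly to $0$ during the window. After the window the martingale does not move, and $A_Jf_I=0$. By Burkholder's inequality, we have the following conditional estimate:
\begin{equation}\label{e.window}
\|\text{change of }f\|_s+\|\text{change of the remainder}\|_s\lesssim|X|/a\,.
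\end{equation}

For the transposes we make the same construction with the two types exchanged. In both cases $|f|$ is bounded in terms of $N$ alone, since there are at most $H$ steps and $\sigma\gtrsim1$.

\begin{lemma}\label{l.round}
Suppose that a round of size $M$ is entered with values $f,X$, and put $\omega=|f|+|X|/M$. Let $f',X'$ be the values at its end, and let $E$ be the change of the remainder. Then $X'=0$ unless the round fails, and conditionally on the past,
\begin{equation}\label{e.round}
\|f'\|_s+\frac{\|X'\|_s}M+\frac{\|E\|_s}{\log N}\le C\delta^{-\alpha}\omega\,,
\end{equation}
with $C$ independent of $\delta$. For the transposes, the same holds with $\delta^{\alpha-1}$ in place of $\delta^{-\alpha}$. If the martingale is started inside the round, the left side of \eqref{e.round} is at most $C(\delta)$, and $|X'|\le\Gamma$ unless the round fails.
\end{lemma}

\begin{proof}
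After the first block, the pending part has norm $O(M\omega)$. The second block removes it. By \eqref{e.window}, the cost is $O(M\omega/a_2)=O(\delta^{-\alpha}\omega)$. From then on the martingale is constant, since every later block of type $2$ is entered with $X=0$. Each of the $O(\log N)$ returns adds at most $|f'|$ to the remainder. A failing block leaves $|X'|\le(M+1)|f'|$. This proves \eqref{e.round}.

For the transposes, the first block removes the pending part at cost $O(\omega)$. The second creates a pending part of norm $O(a_2\omega)$. The third removes it, or reduces it if that block fails early, at cost $O(a_2\omega/a_3)=O(\delta^{\alpha-1}\omega)$. The rest of the argument is unchanged.

Now start inside block $i$, with $f=1$ and $X=0$. If $i\le2$, the preceding estimates apply, since the rest of a window contributes no more in $L^s$ than a constant times its amplitude. Let $i\ge3$. If the block fails, it leaves $|X'|\lesssim M$. If it returns, it leaves $|X|\le z_i$. In that case either the process stops and $|X'|\le\Gamma$, or the round fails and $|X'|\le M$, or the next block has $|X|\le\Gamma a_{i+1}$. In the last case \eqref{e.window} gives a cost $O(\Gamma)$, after which the martingale is constant for the rest of the round.
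\end{proof}

\begin{proof}[Proof of Proposition \ref{p.model}]
Let $\omega_l$ be the value of $\omega$ at the beginning of the $l$th round after the one in which the martingale starts. Put $\omega_l=0$ if that round does not occur. We have $\|\omega_1\|_p\le C(\delta)$. A new round occurs only after a failure, and $1/p-1/s\ge\gamma/p$. Hence H\"older's inequality and Lemmas \ref{l.fail} and \ref{l.round} give
\[
\|\omega_{l+1}\|_p\le C\delta^{-\alpha+\gamma^2/p}\|\omega_l\|_p\,.
\]
For the transposes the factor is $C\delta^{\alpha-1+\gamma^2/q}$, in the $L^q$ norm. By \eqref{e.alpha} we can fix $\delta$ so that both factors are at most $1/2$. Then $\sum_l\|\omega_l\|_p\lesssim1$.

Summing \eqref{e.round} over the rounds shows that the final value of $f$ has $L^p$ norm $O(1)$, and the final remainder has $L^p$ norm $O(\log N)$. If the last round fails, its size is less than $2/\delta$. Otherwise the final pending part is at most $\Gamma$ in modulus. So the final pending part has $L^p$ norm $O(1)$.
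\end{proof}

\section{The Counterexample}\label{s.network}

\subsection{Smoothing the model}
Call an operator \emph{triangular} if its kernel vanishes unless $y\le x$. Put
\[
G=\frac1{\log N}\sum_IA_I\,,\qquad\widetilde G=\frac1{\log N}\sum_I\widetilde A_I\,,\qquad\ell=L^{-H}.
\]
The cubes of generation $j$ contribute to $\widetilde G$ a kernel of size $O(L^{jn})$ and Lipschitz constant $O(L^{j(n+1)})$, supported in $|x-y|\le L^{-j}$. So $\widetilde G$ has a standard kernel with $\eta=1$ and $C_K\lesssim1$. It is triangular, by the choice of the supports of $u$ and $v$. Also $\|G-\widetilde G\|_\infty\lesssim H/L$. Fix $L\ge30$ so large that
\begin{equation}\label{e.close}
\|(G-\widetilde G)b\|_\infty+\|(G-\widetilde G)^*b\|_\infty\le1\qquad\text{if }\|b\|_\infty\le2^nC_N\,.
\end{equation}
For cubes $I,J$ of generation $H$, the kernel of $G$ has a constant value $G_{JI}$ on $J\times I$. If $G_{JI}\ne0$, then $z_J-z_I\ge(L\ell/3)\e\ge7\ell\e$.

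Let $Q$ be a cube of side $\ell(Q)\in[8\ell,10]$. Take the least $k\ge0$ with $L^{-k}\le\ell(Q)/8$. The cubes $I\subset Q$ of generation $k$ fill at least $(3/4)^n$ of $Q$. Let $b$ be the multiple of $\sum_If_I$ with $\langle b\rangle_Q=1$. Then $b$ is constant on cubes of generation $H$, and
\begin{equation}\label{e.weak}
\|b\|_\infty\le2^nC_N\,,\qquad\|b\|_p+\|Gb\|_p\lesssim|Q|^{1/p}\,.
\end{equation}
Indeed, generations $j\ge k$ are handled by Proposition \ref{p.model}. A generation $j<k$ contributes $O(L^{jn/p'}|Q|)$ to $\|Gb\|_p$, and these terms sum to $O(|Q|^{1/p})$. The same construction works for $G^*$ and $q$.

The next proposition cancels $\widetilde Gb$. In it, $o(1)$ refers to $m\to\infty$, with $N$ and $L$ fixed, and is uniform in $Q$.

\begin{proposition}\label{p.network}
Assume $(n-1)(1/p+1/q)>n$. For every large $m$ there is a triangular operator $S$ which has property (1) of Theorem \ref{t.counter} and satisfies $\|S\|_\infty+\|S^*\|_\infty\lesssim1$. For $Q$ and $b$ as above there is a bounded function $h$, supported in $\{x\ge z_Q\}$, such that
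\begin{gather}
\|h\|_p\lesssim|Q|^{1/p}+o(1),\qquad\|\widetilde Gh\|_\infty+\Big|\int_Qh\Big|=o(1),\label{e.h}\\
\|S(b+h)+\widetilde Gb\|_\infty\le1+o(1).\label{e.cancel}
\end{gather}
The same holds for the transposes, with $q$ in place of $p$, and with $h$ supported in $\{x\le z_Q+\ell(Q)\e\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.counter}]
Let $T=\widetilde G+S$, with $m$ large. It has property (1). Testing on $\one_{[0,1)^n}$ gives $\|T\|_2\ge cN/\log N-C$.

If $\ell(Q)>10$, use the normalized indicator of $Q\setminus[-1,2]^n$, which $T$ and $T^*$ annihilate. If $\ell(Q)<8\ell$, use $\one_Q$. This works because the kernel of $\widetilde G$ is $O(\ell^{-n})$, and $S$ and $S^*$ are bounded on $L^\infty$.

For the other cubes take $\one_Q(b+h)$. If $x\in Q$ and $z_Q\le y\le x$, then $y\in Q$. Since $T$ is triangular, it follows that on $Q$
\[
T\big(\one_Q(b+h)\big)=T(b+h)=\widetilde Gh+\big(S(b+h)+\widetilde Gb\big).
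\]
The right side is bounded by $1+o(1)$. Since $|Q|\ge(8\ell)^n$, the function $\one_Q(b+h)$ has mean $1+o(1)$ on $Q$ and $L^p$ norm $O(|Q|^{1/p})$. Dividing it by its mean gives $b^1_Q$. The construction of $b^2_Q$ is symmetric.
\end{proof}

It remains to prove Proposition \ref{p.network}. By its hypothesis, we can fix $\alpha_1,\alpha_2>0$ with
\begin{equation}\label{e.exponents}
\alpha_1p<n-1,\qquad\alpha_2q<n-1,\qquad\alpha_1+\alpha_2>n\,.
\end{equation}

\subsection{The network}
Let $\rho=2^{-m}\ell$. For $0\le j\le m$, let $\mathcal G_j$ be the partition of $[0,1)^n$ into grid cubes of side $2^j\rho$. Thus $\mathcal G_m$ is generation $H$. The members of $\mathcal G_0$ are called \emph{cells}. We build a finite directed graph. Each vertex has a \emph{position} in $\rho\mathbf Z^n$ and a \emph{level}. Different vertices may share a position.

Each $I\in\mathcal G_j$ has two vertices $I^+$ and $I^-$ of level $j$, at the positions $z_I\pm3\cdot2^j\rho\e$. A \emph{wire} of level $j$ is a directed path with $2^j$ edges, whose inner vertices are new, equally spaced, and of level $j$. The edges of the graph are the following.
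\begin{itemize}
\item[(1)] If $I\in\mathcal G_j$, $j<m$, has the parent $\hat I\in\mathcal G_{j+1}$, there are wires of level $j$ from $I^+$ to $\hat I^+$ and from $\hat I^-$ to $I^-$.
\item[(2)] If $I,J\in\mathcal G_m$ and $G_{JI}\ne0$, there is a wire of level $m$ from $I^+$ to $J^-$.
\item[(3)] Each cell $c$ has two \emph{terminal} vertices $c^{\rm in}$ and $c^{\rm out}$, of level $0$ and position $z_c$. There are edges $c^{\rm in}\to c^+$ and $c^-\to c^{\rm out}$.
\end{itemize}
Along an edge in (1) or (3), the position increases by a vector in $\rho\{2,3,4\}^n$. Along an edge in (2) it increases by a vector in $\rho\{1,\dots,1/\ell\}^n$. In particular the graph has no directed cycles.

A vertex $\xi$ of level $j=j(\xi)$ has the weight $\pi_\xi=(2^j\rho)^n$. The edges in (3) have weight $\rho^n$. An edge $\xi\to\zeta$ on a wire of level $j$ has the weight $\pi_{\xi\zeta}=(2^j\rho)^n$, with one exception: the last edge of the wire from $I^+$ to $J^-$ in (2) has the weight $G_{JI}\ell^{2n}$.

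A position is shared by $O(1)$ vertices of each level $j<m$, since the wires in (1) stay within $O(2^j\rho)$ of their cubes. It is shared by at most $C(N,L)$ vertices of level $m$. So we can give the non-terminal vertices at each position distinct positive integers $i(\xi)$, with $i(\xi)\lesssim j(\xi)+1$ below level $m$, and $i(\xi)\le C(N,L)m$ at level $m$.

Let $\psi_i(x)=\sin(2\pi ix_1)\prod_{l\ge2}\sin(\pi x_l)$ on $[0,1]^n$, and $\psi_i=0$ elsewhere. These functions are orthogonal, have mean zero, and have Lipschitz constant $O(i)$. For a non-terminal vertex $\xi$ at the position $z$, let $r_\xi$ and $r^*_\xi$ be the copies of $\psi_{i(\xi)}$ on
\[
z+\rho[\tfrac15,\tfrac25]^n\qquad\text{and}\qquad z+\rho[\tfrac35,\tfrac45]^n,
\]
normalized so that $\int r_\xi^2=\int(r^*_\xi)^2=\rho^n$. Fix a Lipschitz function $w\ge0$, supported in $[-\frac15,\frac65]^n$, whose integer translates sum to $1$. It equals $1$ on $[\frac15,\frac45]^n$. Put $w_c(x)=w((x-z_c)/\rho)$ and $r_{c^{\rm in}}=r^*_{c^{\rm out}}=w_c$. Each non-terminal $r_\xi$ or $r^*_\xi$ is orthogonal to every $w_c$, and to every function that is constant on the grid of side $\rho$.

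Define
\[
R_\xi(f)=2^{-\alpha_1j(\xi)}\rho^{-n}\langle f,r_\xi\rangle,\qquad R^*_\xi(g)=2^{-\alpha_2j(\xi)}\rho^{-n}\langle g,r^*_\xi\rangle,
\]
and let $S$ be the operator with
\begin{equation}\label{e.S}
\langle Sf,g\rangle=\sum_{\xi\text{ non-terminal}}\pi_\xi R_\xi(f)R^*_\xi(g)-\sum_{\xi\to\zeta}\pi_{\xi\zeta}R_\xi(f)R^*_\zeta(g)\,.
\end{equation}
In every term, the support of the function $r$ lies coordinatewise below that of the function $r^*$. So $S$ is triangular.

A term whose highest level is $j<m$ has a kernel of size $O(2^{-j(\alpha_1+\alpha_2-n)}\rho^{-n})$. Its Lipschitz constant is larger by a factor $O((j+1)/\rho)$, and it is supported in $|x-y|\le6\rho$. Each point $x$, and each point $y$, is involved in $O(1)$ such terms. By \eqref{e.exponents} we can sum over $j$. We obtain a standard kernel with $C_K\lesssim1$, whose row and column integrals are $O(1)$. The terms involving level $m$ obey the same estimates with $j=m$ and with constants depending on $N$ and $L$. Their contribution to all these bounds is at most $C(N,L)m2^{-m(\alpha_1+\alpha_2-n)}=o(1)$. This proves the assertions about the kernel of $S$.

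\subsection{The correction}
Let $\tilde b$ be the function on $[0,1)^n$ which equals $\rho^{-n}\langle b,w_c\rangle$ on each cell $c$. Then $\|\tilde b\|_p\lesssim\|b\|_p$. Since $b$ is bounded and constant on cubes of generation $H$, we have $\|G\tilde b-Gb\|_\infty=o(1)$. Define numbers $y_\xi$ recursively by
\begin{equation}\label{e.recursion}
y_{c^{\rm in}}=\tilde b|_c\,,\qquad\pi_\zeta y_\zeta=\sum_{\xi\to\zeta}\pi_{\xi\zeta}y_\xi\quad(\zeta\text{ non-terminal}).
\end{equation}
The weights have been chosen so that the solution is explicit. At $I^+$, and at the inner vertices of the wires leaving it, $y=\langle\tilde b\rangle_I$. At $I^-$, and at the inner vertices of the wire from $\hat I^-$ to $I^-$, the value of $y$ is the constant value of $G\tilde b$ on $I$. Put
\[
h=\sum_{\xi\text{ non-terminal}}2^{\alpha_1j(\xi)}y_\xi r_\xi\,.
\]
Only vertices that can be reached from a cell $c$ with $\langle b,w_c\rangle\ne0$ contribute. Hence $h$ is supported in $\{x\ge z_Q\}$.

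\begin{proof}[Proof of inequality \eqref{e.cancel}]
By orthogonality, $R_\xi(b+h)=y_\xi$ at every vertex other than the $c^{\rm out}$. By \eqref{e.recursion}, all terms of \eqref{e.S} cancel for $f=b+h$, except those of the edges $c^-\to c^{\rm out}$. Therefore
\[
S(b+h)=-\sum_c(G\tilde b)|_c\,w_c\,.
\]
The sum may be extended to the whole grid of side $\rho$, because $G\tilde b$ vanishes outside $[0,1)^n$. The function $\widetilde Gb$ has Lipschitz constant at most $C(N,L)$. So \eqref{e.close} gives $|(G\tilde b)|_c-\widetilde Gb(x)|\le1+o(1)$ on the support of $w_c$. Since the $w_c$ form a partition of unity, \eqref{e.cancel} follows.
\end{proof}

\begin{proof}[Proof of inequalities \eqref{e.h}]
Let $h_j$ be the sum of the absolute values of the terms of $h$ of level $j$. For $j<m$, each $I\in\mathcal G_j$ accounts for $O(2^j)$ such terms, and their supports have bounded overlap. As $|I|=2^{jn}\rho^n$,
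\[
\|h_j\|_p^p\lesssim2^{j\alpha_1p}\,2^j\rho^n\sum_{I\in\mathcal G_j}\big(|\langle\tilde b\rangle_I|^p+|\langle G\tilde b\rangle_I|^p\big)
\le2^{j(\alpha_1p+1-n)}\big(\|\tilde b\|_p^p+\|G\tilde b\|_p^p\big).
\]
Similarly, $\|h_m\|_p^p\le C(N,L)2^{m(\alpha_1p+1-n)}=o(1)$. By \eqref{e.exponents} and \eqref{e.weak},
\[
\sum_j\|h_j\|_p\lesssim|Q|^{1/p}+o(1).
\]
This proves the first inequality. Every term of $h$ has mean zero and is supported in a cube of side at most $\rho$ inside $[-1,2]^n$. The kernel of $\widetilde G$ is Lipschitz, so $\|\widetilde Gh\|_\infty\le C(N,L)\rho\sum_j\|h_j\|_1=o(1)$. Only the terms whose support meets $\partial Q$ contribute to $\int_Qh$. They lie in a set of measure $O(\rho)$, so H\"older's inequality gives $|\int_Qh|=o(1)$.
\end{proof}

Transposition reverses every edge of the graph, and exchanges $r_\xi$ with $r^*_\xi$ and $\alpha_1$ with $\alpha_2$. The reversed recursion computes averages at the vertices $I^-$ and values of $G^*$ at the vertices $I^+$. The same proofs therefore apply to the transposes, now using $\alpha_2q<n-1$. This completes the proof of Proposition \ref{p.network}, and of Theorem \ref{t.counter}.

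\end{document}
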